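\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Polynomial periodicity of integral homology]{Polynomial Periodicity of the Integral Homology of Congruence Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex quasi-projective variety and $X_N$ its cover with group $H_1(X;\Z/N)$. The Betti numbers of $X_N$ are known to be polynomial periodic in $N$. We prove that so is the whole integral homology, in every degree: for large $N$ in a fixed residue class, $H_i(X_N;\Z)$ is a sum of a fixed list of cyclic groups $\Z$ and $\Z/cN^b$, with multiplicities that are polynomials in $N$.

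The torsion depends on the non-reduced structure of the Alexander modules of $X$. We show that this structure is locally constant along torsion cosets of subtori, and that every module with this property has polynomial periodic coinvariants.
\end{abstract}

\maketitle

\section{Introduction}

Fix a free abelian group $\Lambda$ of rank $n$. We write $R=\Z[\Lambda]$, with monomials $t^\lambda$, and put $x_\lambda=t^\lambda-1$. For an $R$-module $M$ let $M_N=M\otimes_R\Z[\Lambda/N\Lambda]$. The letter $X$ stands for a connected smooth complex quasi-projective variety with a surjection $\pi_1(X)\to\Lambda$. Its \emph{congruence cover} $X_N$ is the cover with group $\Lambda/N\Lambda$.

Call a sequence of abelian groups $H(N)$ \emph{polynomial periodic} if there is a modulus such that, for all large $N$ in each residue class,
\begin{equation}\label{eq:pp}
H(N)\cong \Z^{P_0(N)}\oplus\bigoplus_{j=1}^s\bigl(\Z/c_jN^{b_j}\bigr)^{P_j(N)},
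\end{equation}
where $s$, $P_j\in\Q[x]$, $c_j\in\Q_{>0}$ and $b_j\in\Z_{\ge0}$ depend only on the class.

Sarnak and Adams \cite{SA} proved that the Betti numbers of $X_N$ are polynomials on residue classes. There are analogues for branched covers \cite{Hi,Sa} and for Hodge numbers \cite{Bu}. These results come from counting torsion points on cohomology jump loci, which for $X$ are finite unions of torsion cosets of subtori \cite{Si,Ar,BW}.

Much less is known about torsion, which occurs already for line arrangements; see \cite{Su,CDS}. Jump loci over finite fields compute mod $p$ Betti numbers when $p$ is prime to the degree of the cover \cite{MS}. The exponential growth rate of the order of the torsion is a Mahler measure \cite{Le,Di}, studied for cyclic covers of varieties in \cite{LL}. For links there are Iwasawa-type formulas for the order of the $p$-part \cite{TU}. To our knowledge, it has been open whether polynomial periodicity extends to the torsion coefficients, even for $H_1$ of line arrangement complements.

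Such an extension is false for general finite complexes. For $N=p^k$ their mod $p$ Betti numbers involve Hilbert--Kunz functions, which need not be polynomial on residue classes \cite{HM}. Moreover, one embedded point that no jump locus detects can destroy periodicity (Example~\ref{ex:embedded}).

\medskip

Our main result, Theorem~\ref{thm:main}, says that \emph{$H_i(X_N;\Z)$ is polynomial periodic for every $X$ and every $i$}.

The proof goes through a class of $R$-modules that we call \emph{linear} (Definition~\ref{def:linear}). Near each prime, such a module is a summand of one that involves only those monomials that are roots of unity modulo the prime. Theorem~\ref{thm:linear} shows that the modules attached to $X$ are linear. Theorem~\ref{thm:alg} shows that $M_N$ is polynomial periodic for every linear $M$.

\medskip

Section~2 introduces linear modules, and Section~3 contains all the geometry. In Section~4 we express lengths of quotients of $M_N$ through Euler characteristics. Section~5 recovers the group structure from these lengths. Some remaining questions are listed in Section~6.

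\section{Linear modules}

We adapt Green's theory of vertices \cite{Gr} to the group $\Lambda$. A \emph{sublattice} is a subgroup $B\subset\Lambda$ with $\Lambda/B$ torsion-free.

\begin{definition}
Let $k$ be a commutative ring. A $k[\Lambda]$-module is \emph{induced from $B$} if it has the form $V\otimes_{k[B]}k[\Lambda]$. For a $k[\Lambda]$-module $M$, let $\fa_B=\fa_B(M)$ be the ideal of all $g\in k[\Lambda]$ such that $g\cdot\id_M$ factors through a module induced from $B$.
\end{definition}

The ideal $\fa_B$ grows with $B$, and $\fa_\Lambda=(1)$. We have $g\in\fa_B$ exactly when $g\cdot \id_M$ lifts through the natural map $\eta:M\otimes_{k[B]}k[\Lambda]\to M$. Thus, for finitely presented $M$, the formation of $\fa_B$ commutes with flat extension of $k$. Its localization at a prime $\fp$ depends only on $M_\fp$, since an isomorphism $M_\fp\cong M'_\fp$ of such modules gives maps $M\to M'\to M$ whose composite is an element outside $\fp$.

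\begin{lemma}\label{lem:mackey}
$\fa_B\,\fa_{B'}\subset\fa_{B\cap B'}$.
\end{lemma}
\begin{proof}
Let $g\cdot\id_M=\eta\sigma$, and let $g'\cdot\id_M$ factor through a module $W$ induced from $B'$. Then $gg'\cdot\id_M=\eta(g'\otimes1)\sigma$ factors through $W\otimes_{k[B]}k[\Lambda]$. Decomposing $W$ along the cosets of $B+B'$ shows that, as a $k[B]$-module, it is induced from $B\cap B'$.
\end{proof}

\begin{definition}\label{def:linear}
The \emph{vertex} $B_\fp$ of $M$ at a prime $\fp$ is the smallest sublattice $B$ with $\fa_B\not\subset\fp$; it exists by Lemma~\ref{lem:mackey}. A finitely generated $R$-module is \emph{linear} if $t^b$ is a root of unity modulo $\fp$ for every prime $\fp$ and every $b\in B_\fp$.
\end{definition}

The sets $\{\fp:B_\fp\subset B\}$ are open, so the vertex is generically constant on each irreducible closed set. By noetherian induction it takes finitely many values, and the sets $S_B=\{\fp:B_\fp=B\}$ are locally closed.

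Given a finite set $\cA\subset\Lambda\setminus0$, put
$$\delta_B=\prod_{a\in\cA\setminus B}x_a .$$
The \emph{flats} of $\cA$ are the sublattices spanned over $\Q$ by subsets of $\cA$.

\begin{lemma}\label{lem:delta}
If $M$ is linear, there are $\cA$ and $m$ such that $\delta_F^m\in\fa_F$ for every flat $F$.
\end{lemma}
\begin{proof}
Each $S_B$ has finitely many generic points. So there is $e\geq 1$ with $x_{eb}\in\fp$ for all $\fp$ and all $b\in B_\fp$. Let $\cA$ consist of the elements $eb$, where $b$ runs through a basis of each vertex. If $\delta_F\notin\fp$, then $B_\fp\subset F$, and so $\fa_F\not\subset\fp$. Hence $\delta_F\in\sqrt{\fa_F}$.
\end{proof}

Let $\K$ be a field of characteristic $0$ and $M$ a finitely generated $\K[\Lambda]$-module. Each $\theta\in\Hom(\Lambda,\K)$ acts as the derivation $t^\lambda\mapsto\theta(\lambda)t^\lambda$. Let $M_\theta$ be the extension of scalars of $M$ along
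$$\K[\Lambda]\to\K[\Lambda][\epsilon],\qquad g\mapsto g+\theta(g)\epsilon,\qquad \epsilon^2=0 .$$
Letting $\K[\Lambda]$ act through the usual inclusion, we get Atiyah's exact sequence
\begin{equation}\label{eq:atiyah}
0\to M\to M_\theta\to M\to0 .
\end{equation}
If $M=\coker\partial$, then $M_\theta$ is the cokernel of $\left(\begin{smallmatrix}\partial&0\\ \theta\partial&\partial\end{smallmatrix}\right)$. Augmenting a system by its derivatives, so that non-reduced structure is seen by ranks, is the technique of deflation; see \cite{Ley} for its use on embedded components. We apply it in Lemma~\ref{lem:numerical}.

\begin{lemma}\label{lem:theta}
If $\theta(B_\fp)=0$, then \eqref{eq:atiyah} splits at $\fp$. If \eqref{eq:atiyah} splits at $\fp$, then the localizations at $\fp$ of all the ideals $\fa_B$ and of the Fitting ideals of $M$ are $\theta$-stable.
\end{lemma}
\begin{proof}
If $W$ is induced from $B$ and $\theta(B)=0$, then $W_\theta=W[\epsilon]$. A factorization $M\to W\to M$ of $g$ therefore gives a lift $M\to W\to W_\theta\to M_\theta$ of $g$. This proves the first claim.

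A splitting at $\fp$ gives an isomorphism $M[\epsilon]\cong M_\theta$ at $\fp$. Now $M_\theta$ is the twist of $M[\epsilon]$ by the automorphism $1+\epsilon\theta$, which preserves each subring $\K[\epsilon][B]$. So this automorphism preserves the localized ideals in question, extended by $\epsilon$.
\end{proof}

\begin{proposition}\label{prop:goodp}
Let $M$ be linear. For all but finitely many primes $p$, the group $M_N$ has no $p$-torsion whenever $p\nmid N$.
\end{proposition}
\begin{proof}
Let $\fp\subset\overline\Q[\Lambda]$ be minimal over a Fitting ideal of $M\otimes\overline\Q$. In characteristic $0$ the radical of a $\theta$-stable ideal is $\theta$-stable. By Lemma~\ref{lem:theta}, the variety of $\fp$ is invariant under the torus $\Hom(\Lambda/B_\fp,\overline\Q^*)$. By linearity it is a torsion coset of this torus.

Thus each set $\{\chi:\dim M\otimes\chi\ge j\}$ of characters over $\overline\Q$ is a finite union of torsion cosets. For large $p$, the corresponding set over $\overline{\mathbb F}_p$ is the union of their reductions, and both contain the same number of $N$-torsion points if $p\nmid N$. Summing over these points gives $\dim M_N\otimes\overline{\mathbb F}_p=\rank M_N$.
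\end{proof}

\begin{example}\label{ex:embedded}
Let $n=2$ and $M=R/\bigl((t_1-1)^2,\,(t_1-1)(t_2-2)\bigr)$. In every characteristic, the only jump locus of $M$ is the subtorus $t_1=1$. There is an embedded point at $(1,2)$, and
$$M_N\cong\Z^N\oplus\Z/\gcd(N,2^N-1).$$
For any $e$, the torsion is bounded along $N=2^ke$ and unbounded along $N=2\cdot3^ke$. Hence $M_N$ is not polynomial periodic.
\end{example}

\section{Alexander modules of varieties}

Let $C$ be the cellular chain complex of the $\Lambda$-cover of a finite complex homotopy equivalent to $X$, and put
$$M^i=\coker(\partial:C_{i+1}\to C_i).$$
Another choice of finite complex changes $M^i$ only by free summands, which do not affect the ideals $\fa_B$. In this section $M=M^i$.

\subsection{Logarithmic forms}

The next proof rotates the phase of a holomorphic gradient flow to remove connecting orbits. This is a standard device of Picard--Lefschetz theory; for one-forms see \cite{KS}. The resulting decomposition is a case of Conley's sum formula \cite{Co}.

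\begin{proposition}\label{prop:novikov}
Let $\xi:\Lambda\to\Z$ be surjective, $B=\ker\xi$, and $s=t^\lambda$ with $\xi(\lambda)=1$. Then $\fa_B(M)$ contains an element of $1+s\Z[B][s]$.
\end{proposition}
\begin{proof}
Write $X=\overline X\setminus D$, with $\overline X$ smooth projective and $D$ a simple normal crossing divisor. By Hodge theory, $\xi$ is the class of $\alpha+\overline\beta$ with $\alpha\in H^0(\Omega^1_{\overline X}(\log D))$ and $\beta\in H^0(\Omega^1_{\overline X})$. Then $\omega=\alpha+\beta$ has imaginary residues, and $\operatorname{Re}\omega$ represents $\xi$.

Let $Y$ be the real oriented blow-up of $\overline X$ along the components of $D$. It is a compact manifold with corners, homotopy equivalent to $X$. On its infinite cyclic cover $\widetilde Y$ defined by $\xi$, the form $\operatorname{Re}\omega$ has a smooth proper primitive $h$.

Let $Z\subset\overline X$ be the zero set of $\omega$ as a section of $\Omega^1(\log D)$. It misses the poles of $\omega$. At points of $Z$ the form vanishes along the strata of $(\overline X,D)$, so its local primitives are locally constant on $Z$. Hence $\omega$ has a primitive near $Z$ that vanishes on $Z$. The preimage of $Z$ in $\widetilde Y$ is thus a locally finite union of disjoint compact connected sets $Z_j$, on each of which $h$ is constant. Add a constant to $h$ so that no $h(Z_j)$ is an integer.

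\emph{The flow.} Choose a Hermitian metric on $T_{\overline X}(-\log D)$ and an angle $|\vartheta|<\pi/2$. Let $w$ be the multiple of the vector dual to $\omega$ for which $\omega(w)=e^{i\vartheta}|\omega|^2$. Its flow preserves the strata and lifts to $\widetilde Y$. It fixes the $Z_j$ and strictly increases $h$ elsewhere. A half-orbit on which $h$ is bounded has its limit set in a single $Z_j$.

Suppose $h$ is bounded on a whole nonconstant orbit. The image of the orbit in $\overline X$ lies in a stratum whose closure meets $Z$, so it avoids the poles. The integral of $\omega$ over it has argument $\vartheta$, and equals the integral over a path with ends in $Z$ that avoids the poles. Such integrals form a countable set. We may therefore choose $\vartheta$ so that no such orbit exists.

\emph{The splitting.} Let $W=h^{-1}[0,m]$ for an integer $m\geq1$. The points whose backward orbit stays in $W$ form a compact set $U$. It is the disjoint union of sets $U_j$, according to the $Z_j\subset W$ that contains the backward limit set.

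Each $U_j$ is closed. Otherwise points of $U_j$ converge to a point of $U_l$ with $l\ne j$. Their backward orbits pass arbitrarily close to $Z_l$ and then leave a fixed small neighbourhood of it. A limit of the exit points lies in $U$, and its forward orbit stays in the closure of that neighbourhood. This is an orbit of the excluded kind.

Flow $W$ forward for time $\tau$, stopping at the level $m$. This gives a decreasing family of compact sets whose inclusions into $W$ are homotopy equivalences. Their intersection is $U\cup h^{-1}(m)$. Take coefficients in the rank one local system of $\Z[B]$-modules on $\widetilde Y$ given by the $\Lambda$-cover. By continuity of sheaf cohomology, restriction is an isomorphism
$$R\Gamma_c\bigl(h^{-1}[0,m)\bigr)\cong\bigoplus_jR\Gamma_c\bigl(U_j\cap\{h<m\}\bigr).$$
If $h(Z_j)<1$, the set $U_j\cap\{1\le h<m\}$ is the product of a compact set with $[1,m)$, so its compactly supported cohomology vanishes. Consequently
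\begin{equation}\label{eq:split}
R\Gamma_c\bigl(h^{-1}[0,1)\bigr)\to R\Gamma_c\bigl(h^{-1}[0,m)\bigr)
\end{equation}
has a left inverse in the derived category of $\Z[B]$-modules.

\emph{The algebra.} Triangulate $Y$ with the image of $h^{-1}(0)$ as a subcomplex. The chains on the part $h\ge0$ of the $\Lambda$-cover form a finite free complex $C^+$ over $\Z[B][s]$, with $C^+[1/s]=C$. Put $V=C^+/sC^+$. The projection $C^+/s^mC^+\to V$ is dual to \eqref{eq:split}, so it has a $\Z[B]$-linear section up to homotopy.

The obstruction $o$ to lifting $\id_V$ to $C^+$ lies in the cohomology $H$ of $\Hom_{\Z[B]}(V,C^+)$, a finitely generated $\Z[B][s]$-module. It satisfies $so=0$, and $o\in s^{m-1}H$ for every $m$. By Krull's intersection theorem an element of $1+(s)$ kills $o$, so $o=0$.

We obtain a chain map $V[s]\to C^+$ that is a quasi-isomorphism modulo $s$. By Nakayama's lemma it is a homotopy equivalence after inverting some $g\in1+(s)$. So a power of $g$, acting on $C$, is homotopic to a map that factors through $V\otimes_{\Z[B]}R$. A null-homotopic map induces on $M^i$ a map that factors through the free module $C_{i-1}$. Hence this power of $g$ lies in $\fa_B(M)$.
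\end{proof}

We pass from $\xi$ to primes by valuations, as in \cite{De}.

\begin{lemma}\label{lem:algebraic}
If $b\in B_\fp$, then $t^b$ is algebraic over the prime field modulo $\fp$.
\end{lemma}
\begin{proof}
Otherwise the fraction field of $R/\fp$ has a discrete valuation $v$, trivial on the prime field, with $v(t^b)\ne0$. The map $\lambda\mapsto v(t^\lambda)$ is a positive multiple of a surjection $\xi$. The element given by Proposition~\ref{prop:novikov} has valuation $0$, so it is not in $\fp$. Thus $B_\fp\subset\ker\xi$, a contradiction.
\end{proof}

\subsection{Roots of unity}

Let $\K$ be algebraically closed of characteristic $0$. A character $\chi:\Lambda\to\K^*$ defines a maximal ideal of $\K[\Lambda]$. The vertex $B_\chi$ of $M\otimes\K$ there equals the vertex of $M$ at the contracted prime. Applying Lemma~\ref{lem:algebraic} to the generic points of the sets $S_B$, we see that
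\begin{equation}\label{eq:finite}
\text{there are only finitely many pairs }(B_\chi,\ \chi|_{B_\chi}).
\end{equation}

For a $\K[\Lambda]$-module $Q$, let $Q^\theta$ be $Q[\epsilon]$ with $g$ acting as $g+\theta(g)\epsilon$.

\begin{lemma}\label{lem:numerical}
We have $\theta(B_\chi)=0$ if and only if
$$\dim M\otimes_RQ^\theta=2\dim M\otimes_RQ$$
for every finite-dimensional module $Q$ supported at $\chi$.
\end{lemma}
\begin{proof}
Tensoring \eqref{eq:atiyah} with $Q$ gives $M\otimes Q^\theta$ as the middle term. So the equality says that the sequence stays exact. If this holds for all such $Q$, then by Krull's theorem it holds for all finitely generated modules over the local ring $S$ at $\chi$. A pure exact sequence with finitely presented quotient splits. Thus the condition is equivalent to the splitting of \eqref{eq:atiyah} at $\chi$, and Lemma~\ref{lem:theta} gives one implication.

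Suppose the sequence splits at $\chi$, and put $B=B_\chi$. The ideal $\mathfrak b=\sum_{B'\subsetneq B}\fa_{B'}S$, summed over sublattices, is proper and $\theta$-stable. It cuts out the locus where the vertex is $B$. For $b\in B$, the element $t^b-\chi(b)$ is nilpotent in $S/\mathfrak b$ by \eqref{eq:finite}. Then so is its derivative $\theta(b)t^b$, whence $\theta(b)=0$.
\end{proof}

The use of a Frobenius element below follows Esnault and Kerz \cite{EK}.

\begin{theorem}\label{thm:linear}
The modules $M^i$ are linear.
\end{theorem}
\begin{proof}
Under a surjection of lattices, an induced module extends to an induced module, so linearity passes to quotients of $\Lambda$. We may assume that $\Lambda$ is $H_1(X;\Z)$ modulo torsion.

Lemma~\ref{lem:algebraic} settles primes of positive characteristic. A prime of characteristic $0$ specializes to a character $\chi$ with algebraic values and the same vertex. By the same lemma, it suffices to show that $\chi|_{B_\chi}$ has finite order. Choose a prime $p$ at which the values of $\chi$ are units, and let $\K=\overline\Q_p$.

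Define $X$ and a base point over a finitely generated field. Its Galois group acts on the profinite completion $\widehat\pi$ of $\pi_1(X)$. Let $\sigma$ be a Frobenius element at a closed point of good reduction, of residue characteristic different from $p$. We use two standard facts.
\begin{itemize}
\item No eigenvalue of $\sigma$ on $\Lambda\otimes\Q_p$ is a root of unity, since $H^1(X)$ has weights $1$ and $2$.
\item For a continuous finite-dimensional representation $Q$ of $\widehat\pi$ over $\K$, the numbers $\dim H_j(X;Q)$ do not change when $Q$ is twisted by $\sigma$. This follows from the comparison with \'etale cohomology.
\end{itemize}

Finite-dimensional modules supported at unit-valued characters are such representations. The numbers $\dim H_j(X;Q)$ and $\dim Q$ determine the ranks of all maps $\partial\otimes Q$, and hence $\dim M\otimes Q$. By Lemma~\ref{lem:numerical}, $\theta$ vanishes on $B_\chi$ exactly when $\theta\sigma^j$ vanishes on $B_{\chi\sigma^j}$. That is,
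$$B_{\chi\sigma^j}\otimes\Q_p=\sigma^{-j}(B_\chi\otimes\Q_p).$$

By \eqref{eq:finite}, two of the characters $\chi\sigma^j$ give the same pair. So a positive power $\tau$ of $\sigma$ preserves $B_\chi\otimes\Q_p$ and fixes the linear form $\log\chi$ on it. As $\tau-1$ is invertible, this form is zero. A $p$-adic unit with logarithm zero is a root of unity.
\end{proof}

\section{Block complexes}

Fix a linear module $M$ and a set $\cA$ as in Lemma~\ref{lem:delta}. We will repeatedly enlarge $\cA$ by nonzero multiples of its elements. This keeps the flats and replaces each $\delta_B$ by a multiple.

Everything in this section depends on three parameters: a discrete valuation ring $O\supset\Z$, an element $0\ne\mu\in O$, and $N\ge1$. The word \emph{fixed} means independent of the parameters. We write $\pi$ for a uniformizer and $\ell$ for length over $O$. The aim is a formula for $\ell(M_N\otimes O/\mu)$.

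\subsection{Admissible complexes}

Let $\Gamma$ be a fixed free abelian group of finite rank with a fixed homomorphism $\Lambda\to\Gamma$. Put $k=O[\Gamma]$, with augmentation ideal $\fu$, and write $u^\lambda\in k$ for the image of $\lambda$. Let
$$A=k[\Lambda],\qquad z^\lambda=u^\lambda t^{-N\lambda}.$$
In group homology and coinvariants, $\Lambda$ always acts through $z$.

For each flat $B$ choose a finite free resolution $P_B$ of $\Z$ over $\Z[\Lambda/B]$, with equivariant maps of resolutions $P_B\to P_{B'}$ for $B\subset B'$ that compose strictly. To get these, pick a basis of $\Hom(\Lambda/B',\Z)$ for every flat $B'$. Cut $(\Lambda/B)\otimes\mathbb R$ into cells by the integer level sets of the functionals picked for all $B'\supset B$. The projections induce maps of face posets, and we take the normalized chains of their nerves. We place $P_B$ in cohomological degrees $\le0$.

\begin{definition}
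A \emph{block complex} is a cochain complex $E$ of $A$-modules, in a fixed finite range of degrees, with a decomposition $E=\bigoplus_BE_B$ of graded modules indexed by flats, such that
$$d(E_B)\subset\bigoplus_{B'\supset B}E_{B'},\qquad z^b=1\text{ on }E_B\text{ for }b\in B.$$
A block complex \emph{over a flat $F$} is defined likewise, with $k[F]$-modules and flats $B\subset F$. We put
$$\Phi(E)=\bigoplus_BE_B\otimes_{\Z[\Lambda]}P_B,\qquad h^j(E)=\ell\bigl(H^j\Phi(E)\bigr).$$
The differential of $\Phi(E)$ is the total one, formed using the maps $P_B\to P_{B'}$.
\end{definition}

Each block $E_B$ is a complex. The complex $\Phi(E)$ has a finite filtration whose pieces compute the hyperhomology of $\Lambda/B$ with coefficients in $E_B$.

To record the dependence on the parameters, we use \emph{recipes}. A recipe is a fixed finite list of instructions producing submodules of free modules $A^r$. It starts from $0$ and $A^r$. It may use sums, direct sums, enlargement of $\Gamma$ by a direct factor, and images and preimages under fixed matrices over $\Z[\mu][\Gamma\times\Lambda]$. One more instruction is allowed:
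\begin{itemize}
\item[$(*)$] from $U'\subset U$, where a fixed power of $x_{eb}$ kills $U/U'$ for fixed $e\ge1$ and $b$, form $U'+(z^b-1)U$.
\end{itemize}

\begin{definition}
A block complex $E$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] For each $B$, a fixed power of $x_a$ kills $E_B$ for all $a$ in a fixed subset of $\cA$ spanning $B\otimes\Q$.
\item[(A2)] $\mu E=0$, and a fixed power of $\fu$ kills the cohomology of each block.
\item[(A3)] For each flat $F$ there are a block complex $V$ over $F$ satisfying (A1), and block-preserving $A$-linear chain maps $E\to V\otimes_{k[F]}A\to E$ whose composite is a fixed power of $\delta_F$.
\item[(A4)] The terms of the blocks are quotients $U/U'$ of submodules produced by a recipe, and the differential is induced by fixed matrices as above.
\end{itemize}
\end{definition}

\begin{example}\label{ex:start}
Take $\Gamma=0$ and $E=E_0=M\otimes O/\mu$ in degree $0$. This is admissible by Lemma~\ref{lem:delta}, and $h^0(E)=\ell(M_N\otimes O/\mu)$.
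\end{example}

Let $H$ be a cohomology module of a block $E_B$ of an admissible complex. Fix a splitting $\Lambda=B\oplus\Lambda'$ and put $d(H)=\rank\Lambda'$. By (A1), (A2) and (A4), $H$ is finitely generated over $O[\Lambda']$, acting through $t$. Let $\rho(H)$ be its length at the prime $\pi O[\Lambda']$.

\begin{lemma}\label{lem:euler}
The groups $H_q(\Lambda';H)$ have finite length, and
$$\sum_q(-1)^q\,\ell\bigl(H_q(\Lambda';H)\bigr)=N^{d(H)}\rho(H).$$
For $q>0$ they are killed by a fixed power of $\delta_B$.
\end{lemma}
\begin{proof}
We may replace $H$ by the quotients $\fu^jH/\fu^{j+1}H$, on which $z^\lambda=t^{-N\lambda}$. By (A3) with $F=B$, a fixed power of $\delta_B$ on such a quotient factors through a module $V'\otimes_\Z\Z[\Lambda']$ with $\fu V'=0$. This has no higher homology, because $\Z[\Lambda']$ is free over $\Z[N\Lambda']$.

For the formula, filter further by powers of $\pi$ to get modules $H'$ over $\kappa[\Lambda']$, where $\kappa=O/\pi$. Their homology is $\operatorname{Tor}^{\kappa[\Lambda']}(H',\kappa[\Lambda'/N\Lambda'])$. A finite free resolution shows that its Euler characteristic is $N^{d(H)}\rank H'$.
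\end{proof}

Call an $A$-module $Q$ \emph{tame} if a fixed power of $\delta_F$ lies in $\fa_F(Q)$ for every flat $F$. The terms of an admissible complex are tame.

\begin{lemma}\label{lem:bounded}
Let $Q$ be tame.
\begin{enumerate}
\item For $a\in\cA$, the kernel, image and cokernel of a fixed power of $x_a$ on $Q$ are tame.
\item Suppose $c\in\Lambda\setminus0$ lies in the $\Z$-span of every subset of $\cA$ whose $\Q$-span contains it. Then a fixed power of $x_c$ kills the $x_c$-power torsion of $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $a\notin F$, then $x_a$ is injective on any module induced from $F$, since such a module is graded by the torsion-free group $\Lambda/F$.

(1) The three constructions are $A$-linear functors, so it suffices to examine their values on a module $W$ induced from $F$. If $a\in F$, the values are induced from $F$. If $a\notin F$, the kernel is zero, the image is isomorphic to $W$, and the cokernel is killed by a fixed power of $\delta_F$.

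(2) Suppose fixed powers of the $x_a$ with $a\in I\subset\cA$ kill $Q$, where $I$ may be empty. We use descending induction on the rank of the flat $F$ spanned by $I$. If $c\in F$, then $x_c\in(x_a:a\in I)$ and we are done. Otherwise the torsion lies in the kernel of a fixed power of $\delta_F$. By (1), this kernel has a filtration of fixed length with tame quotients, each killed by a fixed power of some $x_a$ with $a\in\cA\setminus F$. The induction hypothesis applies to them, and the conclusion is stable under extensions.
\end{proof}

\subsection{A formula for the lengths}

\begin{proposition}\label{prop:lengths}
For admissible $E$, each $h^i(E)$ is a fixed $\Z$-linear combination of numbers $N^{d(H)}\rho(H)$, where the $H$ are cohomology modules of blocks of admissible complexes.
\end{proposition}
\begin{proof}
Let $\mathcal U$ be a set of flats, closed under passing to larger flats, such that $E_B=0$ for $B\notin\mathcal U$. We use induction on $|\mathcal U|$; the empty case is trivial. It suffices to treat
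$$\chi_{\le i}(E)=\sum_{j\le i}(-1)^jh^j(E).$$
Let $B$ be minimal in $\mathcal U$ and put $\delta=\delta_B$. By (A1), a fixed power $\delta^m$ kills all the other blocks.

\smallskip
\emph{Step 1: removing the low degrees of $E_B$.}
Let $E^-=\tau_{\le i}E_B$ be the canonical truncation. The inclusion multiplied by $\delta^m$ is a chain map $E^-\to E$. Let $E'$ be its cone. Since $\Phi(E^-)$ lies in degrees $\le i$, the long exact sequence and Lemma~\ref{lem:euler} give
\begin{equation}\label{eq:step1}
\chi_{\le i}(E)=\chi_{\le i}(E')+N^{\rank\Lambda/B}\sum_{j\le i}(-1)^j\rho(H^jE_B).
\end{equation}

The complex $E'$ clearly satisfies (A1), (A2) and (A4). For (A3), take $m$ large enough for the complexes $V$ as well, and apply the $A$-linear functor $E\mapsto E'$ to $E\to V\otimes A\to E$. If $B\not\subset F$, it does not change $V\otimes A$. If $B\subset F$, write $\delta=\delta'\delta_F$ with $\delta'\in k[F]$. By (A1), $\delta'^m$ kills the blocks of $V$ above $B$. Let $V'$ be the cone of $\delta'^m:\tau_{\le i}V_B\to V$. Multiplying one or the other summand of the cone by $\delta_F^m$ gives maps $(V\otimes A)'\to V'\otimes A\to(V\otimes A)'$ with composite $\delta_F^m$. So $E'$ is admissible.

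For $j\le i$, the module $H^j(E'_B)$ is killed by $\delta^{2m}$. In the spectral sequence
$$H_q\bigl(\Lambda/B;H^j(E'_B)\bigr)\Longrightarrow H^{j-q}\Phi(E'_B),$$
a term of total degree at most $i$ has $j\le i$ or $q>0$. By Lemma~\ref{lem:euler}, and since $\delta^m$ kills the other blocks, a fixed power $\delta^{m'}$ kills $H^j\Phi(E')$ for all $j\le i$.

Let $y\in R$ be any multiple of $\delta^{m'}$, and let $K(y)=[R\xrightarrow{y}R]$ in degrees $-1,0$. Then
\begin{equation}\label{eq:koszul}
h^j\bigl(E'\otimes_RK(y)\bigr)=h^j(E')+h^{j+1}(E')\qquad(j<i).
\end{equation}
These equations determine $h^j(E')$ for $j\le i$. By \eqref{eq:step1} and \eqref{eq:koszul}, it remains to find $y$ and an admissible $E''$, with blocks in $\mathcal U\setminus\{B\}$, such that $\Phi(E'')$ is quasi-isomorphic to $\Phi(E'\otimes K(y))$.

\smallskip
\emph{Step 2: separating the factors of $\delta$.}
Write $\cA\setminus B=\{a_1,\dots,a_q\}$. If $q=0$, take $y=1$ and $E''=0$. Otherwise we choose, for $j=1,\dots,q$ in turn, a multiple $c_j$ of $a_j$ and a fixed integer $l_j$, and put
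$$y_j=x_{c_j}^{m'},\qquad K_j=K(y_j),\qquad T_j=\bigl[R/y_j^{l_j}\xrightarrow{y_j}R/y_j^{l_j+1}\bigr].$$
For a set $I$ of indices, $K_I$ and $T_I$ denote the tensor products over $j\in I$.

At the $j$-th turn, take $c_j$ divisible enough to satisfy Lemma~\ref{lem:bounded}(2) for the current $\cA$. The terms of $E'\otimes T_I$ with $I\subset\{1,\dots,j-1\}$ are tame by Lemma~\ref{lem:bounded}(1). Take $l_j$ so that $y_j^{l_j}$ kills their $y_j$-power torsion. Then add $c_j$ to $\cA$.

For each of these terms $Q$, the kernel $[y_j^{l_j}Q\to y_j^{l_j+1}Q]$ of the surjection $Q\otimes K_j\to Q\otimes T_j$ is acyclic. By induction on $|I|$, the map $E'\otimes K_I\to E'\otimes T_I$ is a quasi-isomorphism on each block.

The maps $R\to K_j$ onto degree $0$ define a \v Cech complex
$$\bigoplus_{|I|=1}K_I\to\bigoplus_{|I|=2}K_I\to\cdots.$$
Let $K_\bullet$ be its total complex, and define $T_\bullet$ in the same way. Put $y=y_1\cdots y_q$. Then $K_\bullet$ is homotopy equivalent to $K(y)$. Indeed, for indeterminates $y_j$, a check on each monomial shows that the only cohomology of $K_\bullet$ is $\Z[y_1,\dots,y_q]/(y)$, in degree $0$; now specialize. So the block complex $G=E'\otimes T_\bullet$ satisfies $\Phi(G)\simeq\Phi(E'\otimes K(y))$.

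\smallskip
\emph{Step 3: moving to larger flats.}
Up to shifts, $G$ is the sum of the pieces $G_{D,I}=E'_D\otimes T_I$ with $D\in\mathcal U$ and $I\ne\emptyset$. Its differential can only enlarge $D$ and $I$. Let $D\vee I$ be the flat spanned by $D$ and the $c_j$ with $j\in I$. It lies in $\mathcal U\setminus\{B\}$.

Replace $\Gamma$ by $\Gamma\times\Lambda$, with $\Lambda$ mapping diagonally. Let the new factor act on
$$W_{D,I}=G_{D,I}\otimes_\Z P_D$$
through $P_D$. Thus $z$ acts diagonally, and the terms of $W_{D,I}$ are $\Lambda/D$-modules induced from the trivial group. Define
$$E''=\bigoplus_{D,I}\,(W_{D,I})_{D\vee I}$$
with the total differential. Here the subscript means coinvariants, and the summand is placed in the block $D\vee I$.

Let $W=\bigoplus W_{D,I}$, with $W_{D,I}$ in the block $D$. The augmentation $W\to G$ is a quasi-isomorphism on blocks, so $\Phi(W)\simeq\Phi(G)$. The map $\Phi(W)\to\Phi(E'')$ is a quasi-isomorphism too. Indeed, since the terms are induced, the $(D,I)$-pieces of both sides map quasi-isomorphically onto $(W_{D,I})_\Lambda$.

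We check that $E''$ is admissible. The $(D,I)$-summand is killed by fixed powers of $x_a$ for a set of elements $a$ spanning $D\vee I$ over $\Q$. So for a sufficiently divisible fixed $e$, it is killed by a fixed power of $x_{eb}$ for every $b\in D\vee I$. After adding $e\cA$ to $\cA$, this gives (A1). It also shows that the coinvariants are formed by instruction $(*)$, which gives (A4).

The $(D,I)$-summand computes the hyperhomology of $(D\vee I)/D$ with coefficients in $G_{D,I}\simeq E'_D\otimes K_I$. Hence a fixed power of the old ideal $\fu$ kills its cohomology. The new factor of $\Gamma$ acts on $P_D$ by maps equivariantly homotopic to the identity. This gives (A2).

For (A3), apply the functor $E'\mapsto E''$ to a factorization $E'\to V\otimes A\to E'$ for the flat $F$. In the middle term, the summands with $c_j\notin F$ for some $j\in I$ form a subcomplex killed by a fixed power $\delta_F^l$. The other summands involve only elements $y_j$ and $z^b$ of $k[F]$. So the quotient has the form $V''\otimes_{k[F]}A$, where $V''$ is a block complex over $F$ satisfying (A1). The projection onto it, and $\delta_F^l$ times its inclusion, are chain maps with composite $\delta_F^l$. This proves (A3).
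\end{proof}

\section{Polynomial periodicity}

We keep the linear module $M$. Write $M_N=\bigoplus_{k\geq1}\Z/e_k$ with $e_k\geq0$ and $e_{k+1}\mid e_k$. Thus the zeros come first, and $e_k=1$ for large $k$.

A function on $\Q^r$ is \emph{piecewise linear} if it is linear on each piece of a finite partition defined by homogeneous linear equations and inequalities over $\Q$. The same formulas define it over any ordered $\Q$-vector space. Let $\be_i$ denote the $i$-th unit vector.

\begin{lemma}\label{lem:definable}
Restrict $N$ to any residue class modulo a suitable integer $e$. There are pairwise non-associate irreducible elements $G_1=x,G_2,\dots,G_l$ of $\Z[x]$, and a piecewise linear function $L:\Q^l\times\Q\to\Q[x]$, with the following properties. Put $w_p(N)=(v_p(G_i(N)))_i$.
\begin{enumerate}
\item For all large $N$ in the class, all primes $p$, and all rational $\gamma>0$,
$$\sum_k\min(v_p(e_k),\gamma)=L\bigl(w_p(N),\gamma\bigr)(N).$$
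\item Let $\alpha\in\Z_p$ be a root of $G_i$ in the closure of the class. Define $w_0$ by $w_p(N)=w_0+v_p(N-\alpha)\be_i$ for $N$ near $\alpha$. Then, for all rational $\gamma>0$,
$$\lim_{\tau\to\infty}\tau^{-1}L(w_0+\tau\be_i,\tau\gamma)=L(\be_i,\gamma).$$
\end{enumerate}
\end{lemma}
\begin{proof}
By Example~\ref{ex:start} and Proposition~\ref{prop:lengths},
\begin{equation}\label{eq:length}
\ell(M_N\otimes O/\mu)=\sum_{d=0}^nN^d\rho_d,
\end{equation}
where $\rho_d$ is a fixed integer combination of numbers $\rho(H)$, and each $H$ is given by a recipe. The integer $N$ enters the recipes only through $(*)$. Take $e$ divisible by all the integers $e$ used there, and let $N\equiv r\pmod e$. On a module killed by $x_{eb}^m$ we have
$$t^{-Nb}=t^{-rb}\sum_{j<m}\binom{(r-N)/e}{j}x_{eb}^j .$$
With this substitution, the recipes make sense over any valuation ring $O\supset\Z$ with $0\neq\mu\in O$. We may replace $N$ by any $\nu\in O$ for which these finitely many binomial coefficients lie in $O$.

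We extend $\rho(H)$ to this setting, with values in the value group. Divide $H$ by $\mu$, and by sufficiently large fixed powers of the elements $g-1$ and $x_{eb}$, for $g$ in a basis of $\Gamma$ and $b$ in a basis of the flat of $H$. For $e$ divisible enough, this changes nothing for the original parameters. The quotient is a finite $O[\Lambda']$-module. Let $\rho(H)$ be the least valuation of a coefficient of an element of its zeroth Fitting ideal. For the original parameters this is the old $\rho(H)$ times $v(\pi)$.

Aschenbrenner \cite[Theorem A]{As} proved the following. Over a Pr\"ufer domain, the syzygies of a list of polynomials are generated by finitely many syzygies whose degrees are bounded in terms of the number of variables and the number and degrees of the polynomials. The same follows for matrices, one row at a time, and for Laurent polynomials.

The solutions of bounded degree form a free $O$-module of bounded rank, and being a basis of it is a first-order condition. So all submodules in the recipes, and the presentations needed for the Fitting ideals, have bounded size and are described by first-order formulas. Hence $\rho_d$ is a function of $(\nu,\mu)$ defined by one formula in the language of valued fields.

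An injective map of valuation rings is flat, so it commutes with the recipes and with Fitting ideals. Thus $\rho_d$ is unchanged by extension of valued fields and is compatible with coarsening the valuation.

Algebraically closed nontrivially valued fields eliminate quantifiers in the language with sorts for the field and the value group \cite{We}. So $\rho_d$ is a piecewise linear function of the valuations of finitely many nonzero polynomials in $\Z[\nu,\mu]$, wherever these do not vanish. Given a valued field containing $\nu$, and $\gamma>0$, adjoin a transcendental $\mu$ with the valuation
$$v\Bigl(\sum_j f_j\mu^j\Bigr)=\min_j\bigl(v(f_j)+j\gamma\bigr).$$
Let the $G_i$ be $x$ and the irreducible factors of the coefficients of our polynomials with respect to $\mu$. If no $G_i(\nu)$ vanishes, then
$$\sum_d\rho_d\,x^d=L\bigl((v(G_i(\nu)))_i,\gamma\bigr)$$
for a fixed piecewise linear $L$.

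For $(\Q,v_p)$, $\nu=N$ and rational $\gamma$, the valuation on $\Q(\mu)$ is discrete. Then \eqref{eq:length} gives (1).

For (2), take $\nu=x\in\Q(x)$ with the lexicographic valuation
$$f\mapsto\bigl(\operatorname{ord}_\alpha f,\ v_p(\text{leading coefficient of $f$ at }\alpha)\bigr),$$
and let $v(\mu)=(\gamma,0)$. The binomial coefficients are integral, since their values at $\alpha$ lie in $\Z_p$. The argument of $L$ is $((\be_i,w_0),(\gamma,0))$. It lies in the same piece as $(w_0+\tau\be_i,\tau\gamma)$ for large $\tau$, so the first coordinate of its value is the limit in (2). By compatibility with coarsening, this coordinate equals $L(\be_i,\gamma)$.
\end{proof}

\begin{theorem}\label{thm:alg}
If $M$ is linear, then $M_N$ is polynomial periodic.
\end{theorem}
\begin{proof}
Work in a residue class as in Lemma~\ref{lem:definable}, with $N$ large.

\emph{Multiplicities.} The slopes of $L$ in $\gamma$ form a finite set of polynomials. Refine the class so that each is either always or never an integer on it. Order polynomials by their values at infinity, and let $0=\Pi_0<\Pi_1<\dots<\Pi_s$ be zero and the positive integer-valued slopes.

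The slope in $\gamma$ of the left side of Lemma~\ref{lem:definable}(1) is $\#\{k:v_p(e_k)>\gamma\}$. So this number is one of the $\Pi_j(N)$, for every $p$ and all but finitely many $\gamma$. It follows that
$$M_N\cong\bigoplus_{j=1}^s\bigl(\Z/E_j(N)\bigr)^{\Pi_j(N)-\Pi_{j-1}(N)}$$
for some integers $E_j(N)\geq0$.

Fix $j$. Let $g(w)$ be the supremum of $0$ and of those $\gamma>0$ near which $L(w,\cdot)$ is affine with slope at least $\Pi_j$. By quantifier elimination for ordered $\Q$-vector spaces, $g$ is piecewise linear, with the value $\infty$ allowed on some pieces. By construction,
$$v_p(E_j(N))=g(w_p(N)).$$
Take a prime dividing no $G_i(N)$. If $g(0)=\infty$, we see that $E_j(N)=0$ for all large $N$. Otherwise $g(0)=0$ and $E_j(N)\ne0$, which we now assume.

\emph{Large primes.} Let $\Sigma$ be a finite set of primes containing the divisors of the modulus, the constant $G_i$, the divisors of the pairwise resultants of the other $G_i$, and the exceptions in Proposition~\ref{prop:goodp}. A prime outside $\Sigma$ divides at most one $G_i(N)$.

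For nonconstant $G_i$ put $\beta_i=g(\be_i)$. There are $p\notin\Sigma$ and arbitrarily large $N$ in the class with $v_p(G_i(N))=1$. So $\beta_i$ is a nonnegative integer. If $i\ne1$, then $p\nmid N$, and Proposition~\ref{prop:goodp} gives $\beta_i=0$. With $b=\beta_1$, we conclude that
$$v_p(E_j(N))=b\,v_p(N)\qquad(p\notin\Sigma).$$

\emph{The remaining primes.} Let $p\in\Sigma$, and let $\alpha\in\Z_p$ lie in the closure of the class. We claim that $v_p(E_j(N)/N^b)$ is constant for large $N$ that are $p$-adically close to $\alpha$. If $\alpha$ is not a root of any $G_i$, this is clear, since $w_p(N)$ is constant near $\alpha$.

Suppose $G_i(\alpha)=0$. For large $\tau$ we have $g(w_0+\tau\be_i)=\beta\tau+\beta'$ with constants $\beta,\beta'$. Let $\gamma>0$ avoid a suitable finite set. Then all points $(w_0+\tau\be_i,\tau\gamma')$, with $\gamma'$ near $\gamma$ and $\tau$ large, lie in one piece of $L$. Every large integer $\tau$ equals $v_p(N-\alpha)$ for some large $N$ in the class, so the slope of this piece is at least $\Pi_j$ exactly when $\gamma<\beta$. By Lemma~\ref{lem:definable}(2), it is also the slope of $L(\be_i,\cdot)$ near $\gamma$. Hence $\beta=\beta_i$.

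If $i=1$, then $\alpha=0$, $\tau=v_p(N)$ and $\beta=b$. If $i\ne1$, then $\beta=0$ and $v_p(N)$ is constant near $\alpha$. This proves the claim.

By compactness of $\Z_p$, the positive rational number $E_j(N)/N^b$ depends only on $N$ modulo a fixed integer. Refining the class once more gives \eqref{eq:pp}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a connected smooth complex quasi-projective variety. For every $i$ and every surjection $\pi_1(X)\to\Lambda$, the sequence $H_i(X_N;\Z)$ is polynomial periodic. The same holds for the covers of $X$ with group $H_1(X;\Z/N)$.
\end{theorem}
\begin{proof}
The cellular chain complex of $X_N$ is $C\otimes_R\Z[\Lambda/N\Lambda]$, so there is an exact sequence
$$0\to H_i(X_N;\Z)\to M^i_N\to(C_{i-1})_N\to M^{i-1}_N\to0 .$$
The group $(C_{i-1})_N$ is free of rank $N^n\rank C_{i-1}$. Therefore $H_i(X_N;\Z)$ has the same torsion as $M^i_N$, and its rank is
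$$\rank M_N^i+\rank M_N^{i-1}-N^n\rank C_{i-1}.$$
Apply Theorems~\ref{thm:linear} and~\ref{thm:alg}.

For the last statement, write $H_1(X;\Z)=\Lambda\oplus T$ with $T$ finite. On a residue class modulo $|T|$, the quotient $T/NT$ is constant. It defines a finite cover $X'$, again smooth and quasi-projective, whose fundamental group maps onto $\Lambda$. The cover in question is $X'_N$.
\end{proof}

In particular, for every prime $p$, the mod $p$ Betti numbers of $X_N$ are eventually polynomials on residue classes, including the classes divisible by $p$.

\begin{example}
Both the orders and the multiplicities in \eqref{eq:pp} can grow. Let $Y$ be the complement of the zero section in a line bundle of degree one on an elliptic curve. Its fundamental group is the Heisenberg group, and $H_1(Y_N;\Z)=\Z^2\oplus\Z/N^2$. For $X=Y\times(\mathbb C\setminus\{0,1\})$, the K\"unneth formula gives
$$H_2(X_N;\Z)\cong\Z^{2N^2+4}\oplus(\Z/N^2)^{N^2+1}.$$
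\end{example}

\section{Discussion and conclusion}

The theorem covers, in particular, all complements of hyperplane arrangements and all smooth projective varieties. It concerns large $N$, and we have not bounded the period or the point from which \eqref{eq:pp} holds. Such bounds would allow the formula to be found from finitely many Smith normal forms.

Two neighbouring cases are not treated here. For compact K\"ahler manifolds, the Frobenius element in Theorem~\ref{thm:linear} would need a Hodge-theoretic replacement. For branched congruence covers, such as Hirzebruch's covering surfaces, one would also have to control the contribution of the branch locus and of a resolution of singularities.

\end{document}
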